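\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf 1}
\newcommand{\neglig}{o_*}

\begin{document}

\title[Line defects in liquid crystal flow]
{The lifetime of line defects in liquid crystal flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study line defects in the Navier--Stokes Ginzburg--Landau model of Lin
and Liu on $\R^3$, with a planar director, as the core size $\ep$ tends to
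zero. Without flow, such defects move by curvature and live for a time of
order one. We prove that the fluid removes them at once. For fixed
coefficients, every suitable weak solution with energy $O(|\log\ep|)$ is
free of defects outside a set of times of measure
$O(\log|\log\ep|/|\log\ep|)$. The data need not be well prepared. If the
coupling constant $\lambda$ depends on $\ep$, the bound is divided by
$\sqrt\lambda$, and vortex rings show that it is sharp up to powers of
$\log|\log\ep|$. Finally, in the scaling of finite line tension, we prove
subsequential convergence to the defect-free Ericksen--Leslie system,
globally in time and for arbitrary data of bounded energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The molecules of a nematic liquid crystal share a local orientation, which
is described by a director field. A defect is a place where this
orientation cannot be defined continuously. In three dimensions the typical
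defects are curves. They carry a tension, so that a closed loop shrinks. The
loop also pulls on the fluid around it, and the resulting backflow helps to
move it. The subject of this paper is the strength of that effect.

We consider the following system on $\R^3$:
\begin{subequations}\label{lc}
\begin{gather}
u_t+u\cdot\nabla u+\nabla p=\nu\Delta u-\lambda\Dv(\nabla d^T\nabla d),
\qquad \dv u=0,\label{lc.a}\\
d_t+u\cdot\nabla d=\gamma h,\qquad
h=\Delta d+\ep^{-2}(1-|d|^2)d.\label{lc.b}
\end{gather}
\end{subequations}
Here $u$ is the velocity, $d$ is the director, $\ep$ is the size of a defect
core, and $\nu,\lambda,\gamma$ are the viscosity, the elastic coupling and
the relaxation rate. This is the simplified Ericksen--Leslie model of Lin
\cite{Lin1} and Lin and Liu \cite{LL1,LL2}. We take $d$ with values in
$\R^2$. Such directors form an invariant class for the model with
$d\in\R^3$, and their topological defects are lines. We normalize the energy
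as
\[
\E=\int_{\R^3}\Big(\frac{|u|^2}{2\lambda}+e\Big),\qquad
e=\frac12|\nabla d|^2+\frac{(1-|d|^2)^2}{4\ep^2}.
\]
With $L=|\log\ep|$, a defect line costs about $\pi L$ per unit length.

When there is no fluid, the limit $\ep\to0$ at energy $O(L)$ is well
understood. The defects move by mean curvature, by the work of Lin
\cite{Lin2}, Jerrard and Soner \cite{JS1}, Ambrosio and Soner \cite{AS}, and
Lin and Rivi\`ere \cite{LR}. Bethuel, Orlandi and Smets \cite{BOS} proved
this for arbitrary data: the energy splits into a phase, which solves the
heat equation, and a concentrated part, which is a Brakke flow. A ring of
unit radius survives until time $1/(2\gamma)$.

With a fluid, the limit has been studied mainly when $\int e$ stays bounded;
see for example \cite{FHM,Ko,LW}. That assumption excludes line defects of
positive length. Shkoller \cite{Sh} posed the problem of finding the law of
motion of the vortices of \eqref{lc}. For point vortices he conjectured
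transport by the fluid, combined with the gradient flow of the defect
energy. Gan, Hu and Lin \cite{GHL} treated a planar model in which the
transporting velocity is averaged. For lines, the corresponding expectation
is that the normal velocity equals that of the fluid plus $\gamma$ times the
curvature. On the other hand, formal and numerical work on straight
disclinations shows that backflow can greatly reduce the drag
\cite{RK,KLM,TDY,TS}.

\medskip\noindent
{\bf Results.}
We show that in three dimensions no line defect survives on the time scale
of the fluid, unless the coupling is extremely weak. We assume only that
$\E(0)=O(L)$.

In Section \ref{sec_main} we prove (Theorem \ref{thm1}) that
$1-|d|^2=O(\ep^\theta)$, uniformly in space, outside a set of times of
measure at most
\[
C\,\frac{\log L}{\sqrt\lambda\,L}.
\]
This tends to zero when $\lambda$ is fixed, and more generally when
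$\lambda\gg(\log L/L)^2$. No assumption is made on the geometry or the
multiplicity of the defects, and the solution need not be smooth.

In Section \ref{sec_ring} we prove (Theorem \ref{thm2}) that a vortex ring
survives at least until time $c/(\sqrt\lambda\,L\log L)$. Thus the lifetime
is $(\sqrt\lambda\,L)^{-1}$, up to a factor $\log L$ in either direction.

In Section \ref{sec_limit} we take $\lambda=\lambda_1/L$, so that a defect
has finite tension and the physical energy $\lambda\E$ is bounded. We
identify the limit $\ep\to0$ for arbitrary data (Theorem \ref{thm3}). The
phase and the fluid solve the Ericksen--Leslie system, and the concentrated
part of the energy, which in \cite{BOS} is a Brakke flow, is absent.

The idea is that a closed defect exerts a force of order $\lambda L$ on a
very thin set, and a viscous fluid can balance such a force only with a
large dissipation. To make this precise we need a divergence-free test field
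which equals a dilation on the defect set. We construct it in Section
\ref{sec_field}, with a cost that depends only on the length of that set,
however tangled it may be. Sections \ref{sec_energy} and \ref{sec_defect}
contain the preliminary estimates. The methods of Section \ref{sec_defect}
are known: the Jacobian estimate is due to Jerrard and Soner \cite{JS2},
the clearing-out argument follows \cite{BBO,LR}, and the separation of the
phase follows \cite{BOS}. We prove the versions that we need.

\medskip\noindent
{\bf Some Notation and Inequalities.}
We fix $\nu,\gamma,\lambda_0,C_0>0$ and put $\ell=\log L$. Throughout,
$\ep$ is small and
\begin{equation}\label{hyp}
\E(0)\le C_0L,\qquad (C_1\ell/L)^2\le\lambda\le\lambda_0,
\end{equation}
where $C_1\ge1$ is a large absolute constant. Constants implied by
$\lesssim$ may depend on $\nu,\gamma,\lambda_0,C_0$ and on a fixed test
function, but not on $\ep$ or $\lambda$.

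We put $\delta=L^{-A}$. A quantity is \emph{negligible}, written $\neglig$,
if it is $O(\delta^cL^C)$ with absolute exponents $c,C>0$ independent of
$A$. Positive powers of $\ep$ are negligible. Only finitely many exponents
occur, and we fix $A$ so large that every negligible quantity is
$O(L^{-2})$.

We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$ and
$\|\cdot\|=\|\cdot\|_2$. The open $s$-neighborhood of a set $K$ is $K_s$.
The mean of $f$ over $B_s(x)$ is $\langle f\rangle_s(x)$, and $Mf$ is the
maximal function. We fix a radial mollifier $\Phi\ge0$ supported in $B_1$,
and write $\Phi_s=s^{-3}\Phi(\cdot/s)$ and $f_s=\Phi_s*f$.

We identify $\R^2$ with $\mathbb C$, so that $z\wedge z'=(iz)\cdot z'$.
For a field with $|d|\le1$ we put
\begin{gather*}
w=1-|d|^2,\qquad F=\frac{w^2}{4\ep^2},\qquad S=eI-\nabla d^T\nabla d,\\
j=d\wedge\nabla d,\qquad J=\tfrac12\curl j,\qquad q=\dv j=d\wedge h.
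\end{gather*}
Then $\Dv S=-\nabla d^Th$, and
\begin{equation}\label{polar}
\begin{gathered}
g:=\nabla d-id\otimes j=w\nabla d-\tfrac12d\otimes\nabla w,\\
|\nabla d|^2=|j|^2+\tfrac14|\nabla w|^2+w|\nabla d|^2 .
\end{gathered}
\end{equation}
Let $P$ be the Leray projection. We split $j=a+b$ with $b=Pj$. Thus $a$ is
a gradient, and the Sobolev and Hardy inequalities give
\begin{equation}\label{a}
\|a\|_6+\big\||x-x_0|^{-1}a\big\|\lesssim\|\nabla a\|=\|q\|\le\|h\|.
\end{equation}
We shall also use the Gagliardo--Nirenberg inequality
$\|\nabla d\|_4^2\lesssim\|\Delta d\|$ and, for measures $\mu\ge0$, the
duality inequality
\begin{equation}\label{coul}
\int|f|\,d\mu\lesssim\|\nabla f\|
\Big(\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|}\Big)^{1/2},\qquad f\in\dot H^1 .
\end{equation}

\section{Basic Energy Laws}\label{sec_energy}

Let $\mathfrak e=|u|^2/(2\lambda)+e$. The flux of this density is
\[
Q=\Big(\mathfrak e+\frac p\lambda\Big)u+(\nabla d^T\nabla d)u
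-\frac\nu{2\lambda}\nabla|u|^2-\gamma\nabla d^Th .
\]
A \emph{suitable weak solution} is a distributional solution of \eqref{lc}
on $\R^3\times[0,\infty)$, attaining its initial data, with the following
properties. First, $|d|\le1$, the energy is bounded, and
$\nabla u,h\in L^2_{t,x}$. Second,
$p=R_iR_j(u_iu_j+\lambda\partial_id\cdot\partial_jd)$, where the $R_i$ are
the Riesz transforms. Third, there is a set $\T\ni0$ of full measure such
that
\begin{equation}\label{lei}
\int\eta\,\mathfrak e\Big|_{t_1}^{t_2}
+\int_{t_1}^{t_2}\!\!\int\eta\Big(\frac\nu\lambda|\nabla u|^2
+\gamma|h|^2\Big)\le\int_{t_1}^{t_2}\!\!\int Q\cdot\nabla\eta
\end{equation}
for all $t_1<t_2$ in $\T$ and all smooth $\eta(x)\ge0$ that are constant
outside a ball. This is the analogue of the class in \cite{CKN,LL2}. Such
solutions are obtained for all finite-energy data with $|d_0|\le1$ by the
usual Leray regularization, which preserves axial symmetry.

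Put
\[
\D(t)=\lambda^{-1}\|\nabla u\|^2+\|h\|^2 .
\]
Taking $\eta=1$ shows that $\E$ is nonincreasing on $\T$ and that
$\int_0^\infty\D\lesssim L$. For an interval $I$, let $\Delta_I$ be the
oscillation of $\E$ on $I\cap\T$.

We begin with the monotonicity formula. Write
$\Theta(x,s)=s^{-1}\int_{B_s(x)}e$.

\begin{lemma}\label{lem_mono}
Suppose that $|d|\le1$, $\int e\lesssim L$ and $h\in L^2$. Then
\begin{gather}
\partial_s\Theta\ge2s^{-2}\int_{B_s(x)}F-\|h\|(2\Theta/s)^{1/2},
\label{mono}\\
\Theta(x,s)\lesssim L(1+\|h\|),\label{frost}\\
\int_{B_s(x)}e|f|\lesssim s^{1/2}L^2(1+\|h\|)\|\nabla f\|,
\qquad f\in\dot H^1.\label{trace}
\end{gather}
\end{lemma}

\begin{proof}
The hypotheses give $\nabla d\in H^1$. Multiply $\Dv S=-\nabla d^Th$ by
$y-x$ and integrate over $B_s(x)$. Since $\operatorname{tr}S=e+2F$ and
$S\le eI$, we obtain \eqref{mono}. Hence
$\Theta(x,s)^{1/2}\le\Theta(x,R)^{1/2}+(2R)^{1/2}\|h\|$ for $s\le R$.
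Taking $R=(1+\|h\|)^{-1}$ gives \eqref{frost} for $s\le R$. For $s\ge R$
it follows from $\int e\lesssim L$.

Next we claim that
\[
\sup_z\int\frac{e(y)}{|y-z|}\,dy\lesssim L^2(1+\|h\|).
\]
The region $|y-z|\ge1$ contributes $O(L)$. Each of the $O(L)$ dyadic shells
in $\ep^2\le|y-z|\le1$ is controlled by \eqref{frost}. The ball of radius
$\ep^2$ contributes $O(\ep\|\nabla d\|_4^2+\ep^2)$, and
$\|\nabla d\|_4^2\lesssim\|h\|+\ep^{-1}L^{1/2}$. This proves the claim. Now
\eqref{trace} follows from \eqref{coul} and \eqref{frost}.
\end{proof}

A \emph{cutoff at scale $s$} is a smooth $\eta$ with
$\one_{B_s(x)}\le\eta\le\one_{B_{2s}(x)}$ and
$|\nabla^k\eta|\lesssim s^{-k}$. The next lemma shows that the energy in a
small ball cannot change quickly.

\begin{lemma}\label{lem_flux}
If $\eta$ is a cutoff at scale $s\le1$ and $t,t'\in I\cap\T$, then
\[
\Big|\int\eta\,(\mathfrak e(t)-\mathfrak e(t'))\Big|
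\lesssim\Delta_I+s^{-7/10}L^4\int_I(1+\D).
\]
\end{lemma}

\begin{proof}
Apply \eqref{lei} to $\eta$ and to $1-\eta$. It then suffices to prove that
$|\int Q\cdot\nabla\eta|\lesssim s^{-7/10}L^4(1+\D)$ for almost every time.

The terms which involve only $u$, including the pressure $R_iR_j(u_iu_j)$,
contribute at most a constant times
\[
\lambda^{-1}s^{-1}\big(\|u\|_{10/3}^3|B_{2s}|^{1/10}
+\|\nabla u\|\,\|u\|_6|B_{2s}|^{1/3}\big).
\]
This is acceptable, because $\lambda^{-1}\le L^2$ and
$\|u\|_{10/3}^3\lesssim\|u\|^{6/5}\|\nabla u\|^{9/5}$. By \eqref{trace} and
\eqref{frost}, the terms bounded by $e|u|$ or by $|\nabla d||h|$ contribute
$O(s^{-1/2}L^2(1+\D))$.

The remaining term is $\int\partial_id\cdot\partial_jd\,f_{ij}$, where
$f_{ij}=R_iR_j(u\cdot\nabla\eta)$. We have
$\|\nabla f\|\lesssim s^{-1}\|\nabla u\|$, and outside $B_{4s}(x)$ we have
$|f(y)|\lesssim s^{3/2}|y-x|^{-3}\|\nabla u\|$. Use \eqref{trace} inside
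this ball and \eqref{frost} on dyadic shells outside it. Both parts are
$O(s^{-1/2}L^2(1+\D))$.
\end{proof}

\section{Vorticity and the Defect Set}\label{sec_defect}

In this section $|d|\le1$ and $\int e\lesssim L$. We first represent the
vorticity by means of the mollified director, in the spirit of \cite{BBM}.
Fix a smooth radial $\varpi\ge0$ on $\R^2$, supported in $\{|z|<1/4\}$,
with integral one. Let
\[
N(z)=\frac z{|z|^2}\int_{|z'|<|z|}\varpi .
\]
This map is smooth, and $|N(z)-z|\lesssim1-|z|^2$ on the unit disc. For
$s\ge\ep$ define
\begin{gather*}
j^{(s)}=N(d_s)\wedge\nabla d_s,\qquad
J^{(s)}=\varpi(d_s)\nabla d_s^1\times\nabla d_s^2,\\
f^{(s)}=\varpi(d_s)\,\partial_td_s\wedge\nabla d_s,
\end{gather*}
the last when $d$ depends on time. The exterior derivative of the one-form
$N(z)\wedge dz$ is $2\pi\varpi$ times the area form. Therefore
\begin{equation}\label{cartan}
\curl j^{(s)}=2\pi J^{(s)},\qquad
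\partial_tj^{(s)}=\nabla\big(N(d_s)\wedge\partial_td_s\big)+2\pi f^{(s)}.
\end{equation}
Both $J^{(s)}$ and $f^{(s)}$ vanish outside $E_s=\{|d_s|<1/4\}$, and
$|\nabla d_s|\lesssim1/s$.

Let $G=|\nabla d|+w/\ep$, so that $G^2\lesssim e$. The Poincar\'e
inequality gives
\begin{equation}\label{osc}
1-|d_s|\lesssim\langle w+s|\nabla d|\rangle_s\le s\langle G\rangle_s .
\end{equation}
Thus $s\langle G\rangle_s\gtrsim1$ on $E_s$. It follows that
\begin{equation}\label{count}
|E_s|\lesssim s^2L,\qquad
\int_\ep^{\sqrt\ep}s^{-k}\one_{E_s}\frac{ds}s\lesssim(MG)^k\quad(k=1,2),
\end{equation}
where only balls of radius at most $\sqrt\ep$ are needed in $M$.

\begin{lemma}\label{lem_jac}
For $s\ge\ep$,
\begin{equation}\label{jsj}
\|j^{(s)}-j-\nabla(d\wedge d_s)\|_1\lesssim sL,\qquad
\|d\wedge d_s\|\lesssim sL^{1/2}.
\end{equation}
If $\xi\in C_c^\infty(B_r(x);\R^3)$ and $r\ge\sqrt\ep$, then
\begin{equation}\label{jac}
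\Big|\int\xi\cdot J\Big|\lesssim
L^{-1}\|\xi\|_\infty\int_{B_{2r}(x)}e+\sqrt\ep\,L\|\nabla\xi\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
j^{(s)}-j-\nabla(d\wedge d_s)
=(N(d_s)-d)\wedge\nabla d_s-\nabla d\wedge(d_s-d).
\]
Since $\|d_s-d\|+\|N(d_s)-d\|\lesssim sL^{1/2}$, this gives \eqref{jsj}.
Consequently
$|\int\xi\cdot(J-\pi J^{(s)})|\lesssim sL\|\nabla\xi\|_\infty$. Average over
$\ep<s<\sqrt\ep$ with the probability measure $2\,ds/(Ls)$. Then \eqref{jac}
follows from \eqref{count} with $k=2$ and the maximal inequality in $L^2$.
\end{proof}

We call $d$ \emph{regular} if in addition $\|h\|\le L^3$, and we assume this
for the rest of the section. By Lemma \ref{lem_mono},
$\Theta\lesssim L^4$, and
\begin{equation}\label{almost}
\Theta(x,s)+2\int_s^R\Big(\int_{B_\rho(x)}F\Big)\frac{d\rho}{\rho^2}
\le\Theta(x,R)+\neglig,\qquad 0<s\le R\le4\delta .
\end{equation}
The rescaled field $d(x+\ep\,\cdot)$ is bounded, and its Laplacian is
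bounded in $L^2(B_8)$. Interior $H^2$ estimates therefore give
\[
\|\nabla d\|_{L^6(B_{6\ep}(x))}^2\lesssim\ep^{-1},\qquad
|d(x)-d(y)|\lesssim(|x-y|/\ep)^{1/2}.
\]
In particular $w\ge w(x)/2$ on a ball about $x$ of radius comparable to
$\ep w(x)^2$, so that
\begin{equation}\label{point}
w(x)^8\lesssim\ep^{-1}\int_{B_\ep(x)}F .
\end{equation}

For a small absolute constant $\beta\in(0,1/2)$, fixed in the next lemma,
we define the \emph{defect set}
\[
V=\{w\ge\beta\}.
\]
It is compact by \eqref{point}. Let $\tilde j=j/\max(|d|^2,1-\beta)$. This
is the current of the map $d/\max(|d|,\sqrt{1-\beta})$, which has unit
length off $V$. Hence
\begin{equation}\label{jt}
|\tilde j-j|\le2\min(w,\beta)|\nabla d|,\qquad
|\curl\tilde j|\lesssim|\nabla d|^2\one_V .
\end{equation}
Finally, $-\frac12\Delta w+\ep^{-2}(1-w)w=|\nabla d|^2+d\cdot h$. Testing
this equation with $\eta^2w$, where $0\le\eta\le1$ is Lipschitz, gives
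\begin{equation}\label{mod}
\int\eta^2(|\nabla w|^2+F)\lesssim\int\eta^2we+\ep^2\|h\|^2
+\ep^2\int|\nabla\eta|^2F .
\end{equation}

\begin{lemma}\label{lem_decay}
There are absolute constants $\kappa\le1/4$ and $\beta$ such that, for
$\ep/\sqrt\beta\le s\le\delta$,
\[
\Theta(x,\kappa s)\le\tfrac12\Theta(x,s)+Cs\|h\|^2
+Cs^{-1}\Gamma\,(1+\Theta(x,4s)).
\]
Here $\Gamma=\int_{B_{2s}(x)}F$ if $V$ meets $B_s(x)$, and $\Gamma=0$
otherwise.
\end{lemma}

\begin{proof}
Write $B=B_s(x)$. In this proof only the constants called $C_\beta$ depend
on $\beta$. Cover $V\cap B$ by balls $B_{2\ep}(y_i)$, with $y_i\in V\cap B$
and the balls $B_\ep(y_i)$ disjoint. By \eqref{point},
\[
\int_{B_{2\ep}(y_i)}e\lesssim\ep\le C_\beta\int_{B_\ep(y_i)}F .
\]
Thus $\int_{V\cap B}e\le C_\beta\Gamma$. Moreover, for $z\in B$,
\[
\int_{V\cap B}\frac{|\nabla d|^2}{|y-z|}\,dy
\le C_\beta\Big(1+\int_{B_{3s}(z)}\frac{F}{|y-z|}\,dy\Big)
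\le C_\beta(1+\Theta(x,4s)).
\]
In the first step, the balls with $|y_i-z|\le4\ep$ are handled by the $L^6$
bound. The second step is \eqref{almost}, centered at $z$. It follows from
\eqref{jt} that
\[
\|\one_B\curl\tilde j\|_{\dot H^{-1}}^2\le C_\beta\Gamma(1+\Theta(x,4s)).
\]

Now $\dv\tilde j=q+\dv(\tilde j-j)$. Hence $\tilde j$ differs by a field
harmonic in $B$ from
\[
(-\Delta)^{-1}\Big[\curl(\one_B\curl\tilde j)
-\nabla\dv\big(\one_B(\tilde j-j)\big)-\nabla(\one_Bq)\Big].
\]
The interior estimate for harmonic functions gives
\[
\int_{B_{\kappa s}(x)}|j|^2\le C(\kappa^3+\beta^2)\int_Be+Cs^2\|h\|^2
+C_\beta\Gamma(1+\Theta(x,4s)).
\]
Next, $\int_Bwe\le\beta\int_Be+C_\beta\Gamma$. We apply \eqref{mod} with a
cutoff at scale $s/2$, and use $(\ep/s)^2\le\beta$ and \eqref{polar}. The
result is
\[
\int_{B_{\kappa s}(x)}e\le C(\kappa^3+\beta)\int_Be+Cs^2\|h\|^2
+C_\beta\Gamma(1+\Theta(x,4s)).
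\]
Take $\beta=\kappa^3$, with $\kappa$ small, and divide by $\kappa s$.
\end{proof}

\begin{prop}\label{prop_clear}
Let $d$ be regular.

\textup{(a)} If $x\in V$ and $\ep^{1/8}\le s\le\delta$, then
$\Theta(x,s)\gtrsim L$. Consequently $V$ is covered by $O(1/s)$ balls of
radius $s$, and $|V_s|\lesssim s^2$. For $R\ge s$, the set $V\cap B_R(y)$ is
covered by $O(L^3R/s)$ such balls.

\textup{(b)} There is an absolute $\theta_0>0$ such that
\[
\Theta(x,s)\lesssim(s/R)^{\theta_0}L^6\qquad\text{if}\quad
\ep\le s\le R\le\min(\delta,\dist(x,V)).
\]
\end{prop}

\begin{proof}
Part (b) follows by iterating Lemma \ref{lem_decay} with $\Gamma=0$.

Let $x\in V$. By \eqref{point} and \eqref{almost}, there is $c>0$ with
$\Theta(x,s)\ge c$ for $\ep\le s\le4\delta$. For $\sqrt\ep\le s\le\delta$
put $\omega=\Theta(x,4s)-\Theta(x,\kappa s)$. By \eqref{almost},
$\Gamma/s\lesssim\omega+\neglig$ and
$\Theta(x,s)\le\Theta(x,4s)+\neglig$. Lemma \ref{lem_decay} now gives
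\[
\tfrac12\Theta(x,4s)\le C(\omega+\neglig)(1+\Theta(x,4s)).
\]
Since $\Theta(x,4s)\ge c$, this forces $\omega\gtrsim1$. The number of
consecutive windows $[\kappa s,4s]$ between $\sqrt\ep$ and $\ep^{1/8}$ is
comparable to $L$. Adding over them gives $\Theta(x,\ep^{1/8})\gtrsim L$,
and \eqref{almost} extends this to larger radii. For the covering
statements, take a maximal $s$-separated subset of $V$ and use
$\int e\lesssim L$ and $\Theta\lesssim L^4$.
\end{proof}

Away from $V$, the gradient of the director consists of the phase $a$ and
of a Biot--Savart field generated by the defects.

\begin{prop}\label{prop_out}
There is an absolute $\theta\in(0,1/8]$ with the following property. Let
$d$ be regular, let $\ep^{1/8}\le r\le\delta$, and put
\[
O=\R^3\setminus V_{3r},\qquad \sigma=L^{-1}e\,\one_{V_{3r}}\,dx .
\]
Then
\begin{equation}\label{out1}
\sup_Ow+\|g\|_{L^2(O)}+\int_OF\lesssim\ep^\theta .
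\end{equation}
Moreover, there is a function $b'$ with $\|b'\|_{L^2(O)}\lesssim\ep^\theta$
such that
\begin{equation}\label{out2}
|b(x)|\le C\int\frac{d\sigma(y)}{(|x-y|+r)^2}+b'(x),\qquad x\in O .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop_clear}(b) and \eqref{point}, $w$ is bounded by a
positive power of $\ep$ outside $V_r$. Apply \eqref{mod} with $\eta=0$ on
$V_r$, $\eta=1$ outside $V_{2r}$, and $|\nabla\eta|\lesssim1/r$. Together
with \eqref{polar}, this proves \eqref{out1}.

Let $k=(\delta_0-\Phi_r)*(4\pi|x|)^{-1}$, where $\delta_0$ is the Dirac
mass. By Newton's theorem, $k$ is supported in $\overline{B_r}$. The
operator
\[
Tv:=Pv-\Phi_r*Pv=\curl(k*\curl v)
\]
is therefore bounded on $L^2$ and has a kernel supported in
$\overline{B_r}$. By \eqref{jt}, $T\tilde j=0$ on $O$. Hence, on $O$,
\[
b=T(j-\tilde j)+\Phi_r*P(j-\tilde j)
+\curl(-\Delta)^{-1}(\Phi_r*\curl\tilde j).
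\]
The first term involves $j-\tilde j$ only outside $V_{2r}$, so its norm in
$L^2(O)$ is bounded by a positive power of $\ep$. The same holds for the
second term, because $\|j-\tilde j\|_1\lesssim\ep L$.

The field $\Phi_r*\curl\tilde j$ vanishes at $x$ unless $\dist(x,V)\le r$.
In that case $B_{2r}(x)\subset V_{3r}$, and $\sigma(B_{2r}(x))\gtrsim r$ by
Proposition \ref{prop_clear}(a). So \eqref{jac} gives
\[
|\Phi_r*\curl\tilde j(x)|\lesssim r^{-3}\sigma(B_{2r}(x))+r^{-4}\sqrt\ep\,L
\lesssim r^{-3}\sigma(B_{2r}(x)).
\]
Convolution with $|x|^{-2}$ yields \eqref{out2}.
\end{proof}

\section{A Divergence-free Test Field}\label{sec_field}

In this section we show that the fluid can move a defect set in any
prescribed way at a small cost. Let
\begin{equation}\label{scales}
\ep^{1/8}\le r\le\delta^{100},\qquad r_1=r/\delta,\qquad r_2=r/\delta^2 .
\end{equation}

\begin{lemma}\label{lem_field}
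Let $K\ne\emptyset$ be the defect set of a regular director. Let $X$ be a
vector field with $|X|\le1$ and $|\nabla X|\lesssim1/\delta$. There is a
smooth field $\varphi=\curl\psi$, with $\psi$ supported in $K_{2r_2}$, such
that
\begin{gather}
|\varphi|\lesssim1,\quad \|\nabla\varphi\|^2\lesssim\ell,\quad
\|\nabla\varphi\|_{3/2}\lesssim r_2^{1/3},\quad \|\psi\|\lesssim r_2^2,
\label{phi1}\\
\sup_{K_{2r_1}}|\varphi-X|+\|\nabla\varphi\|_{L^2(K_{2r_1})}=\neglig .
\label{phi2}
\end{gather}
\end{lemma}

\begin{proof}
We first extend each component of $X$ along its own coordinate direction.
Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. Let
$\rho_k(x)$ be the distance from $x$ to $K_{3r_1}$ along the line
$x+\R\mathbf e_k$, with $\rho_k=\infty$ if the line misses this set. Put
\[
v=\sum_{k=1}^3(1-\rho_k/r_2)_+X_k\,\mathbf e_k .
\]
Then $|v|\le1$, and $v=X$ on $K_{3r_1}$. The divergence differentiates the
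$k$th component only in the $k$th direction, so $|\dv v|\lesssim1/r_2$.

The field $v$ is rough, but it lives on thin columns. By Proposition
\ref{prop_clear}(a), at most $O(L^3r_2/r_1)$ columns, each of volume
$O(r_1^2r_2)$, meet a given ball of radius $r_2$. Hence
\begin{equation}\label{thin}
|\supp v\cap B_{r_2}(x)|\lesssim\varkappa\,r_2^3,\qquad
\varkappa:=L^3\delta .
\end{equation}

We now smooth $v$ at the scale of the distance to $K$. By Newton's theorem,
$\Phi_1-\Phi_2=-\Delta\Psi$ with $\Psi$ smooth and supported in $B_2$. Write
$\Psi_s=s^{-3}\Psi(\cdot/s)$ and $\psi^s=s^2\curl(\Psi_s*v)$. Then
$|\nabla^k\psi^s|\lesssim s^{1-k}$, and
\begin{equation}\label{tele}
\curl\psi^s=v_s-v_{2s}+s^2\nabla\Psi_s*\dv v .
\end{equation}
Let $s$ run over the $O(\ell)$ values $r_1,2r_1,\dots,s_*/2$, where
$s_*=2^mr_1\in(r_2/2,r_2]$. Choose $\zeta^s\in C_c^\infty(K_{4s})$, equal to
one on $K_{2s}$, with $|\nabla^k\zeta^s|\lesssim s^{-k}$. Define
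\[
\psi=\sum_s\zeta^s\psi^s,\qquad \varphi=\curl\psi .
\]

We have $|\psi|\lesssim\sum_ss\one_{K_{4s}}$ and
$|\nabla\varphi|\lesssim\sum_ss^{-1}\one_{K_{4s}}$. At each point the last
sum is comparable to its largest term. Since $|K_{4s}|\lesssim s^2$, the
three integral bounds in \eqref{phi1} follow. At a given point, $\zeta^s=0$
nearby for small $s$ and $\zeta^s=1$ nearby for large $s$, with a bounded
number of values in between. The terms with large $s$ telescope by
\eqref{tele}, up to an error $O(\sum_ss/r_2)$. Thus $|\varphi|\lesssim1$.

On $K_{2r_1}$ all the cutoffs equal one, and so
\[
\varphi=X_{r_1}-v_{s_*}+\sum_ss^2\nabla\Psi_s*\dv v .
\]
Here $|X_{r_1}-X|\lesssim r_1/\delta$. By \eqref{thin},
$|v_{s_*}|\lesssim\varkappa$, and the sum is at most a constant times
\[
\sum_s\frac s{r_2}\min\Big(1,\frac{\varkappa r_2^3}{s^3}\Big)
\lesssim\varkappa^{1/3}.
\]
The same formula gives $|\nabla\varphi|\lesssim\ell/r_2$ on $K_{2r_1}$. This
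set has measure $O(r_1^2)$, and \eqref{phi2} follows.
\end{proof}

\section{Annihilation of Line Defects}\label{sec_main}

\begin{thm}\label{thm1}
Given $\nu,\gamma,\lambda_0,C_0$, there are $C,\ep_0>0$ with the following
property. Let $\ep\le\ep_0$, and let $(u,d)$ be a suitable weak solution of
\eqref{lc} satisfying \eqref{hyp}. Then there is a set
$Z\subset[0,\infty)$ with
\[
|Z|\le C\,\frac{\log|\log\ep|}{\sqrt\lambda\,|\log\ep|}
\]
such that, for $t\notin Z$, the director is regular and its defect set is
empty. At these times
\begin{equation}\label{free}
\sup_{\R^3}(1-|d|^2)+\|\nabla d-id\otimes a\|+\int F\le C\ep^\theta .
\end{equation}
\end{thm}

\begin{proof}
Estimate \eqref{free} follows from Proposition \ref{prop_out} once $V$ is
empty. Call $t$ \emph{good} if $t\in\T$ and $\D(t)\le L^6$, and \emph{bad}
otherwise. The bad times have measure $O(L^{-5})$. At a good time the
director is regular, and we write $V(t)$ for its defect set.

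\medskip\noindent
\emph{Step 1: the choice of scales.}
Let $n=\lceil\lambda^{-1/2}\rceil$, which is comparable to
$\lambda^{-1/2}$. At a good time the shells
\[
\{x:\ \delta^{99+4k}\le\dist(x,V(t))\le3\delta^{98+4k}\},
\qquad k=1,\dots,n,
\]
are disjoint. Hence there is one $k$, independent of time, for which the
corresponding shell $Y(t)$ satisfies
\[
\int_{\text{good}}\|\nabla u\|_{L^2(Y(t))}^2\,dt\lesssim\lambda L/n .
\]
Put $r=\delta^{100+4k}$. If $C_1$ is large, then \eqref{scales} holds. We
have $\log(1/r)\lesssim n\ell$ and
$Y(t)=\{r_1\le\dist(\cdot,V(t))\le3r_2\}$. Define
\[
\D'=\D+n\lambda^{-1}\|\nabla u\|_{L^2(Y(t))}^2
\]
at good times, and $\D'=\D$ at bad times. Then
$\int_0^\infty\D'\lesssim L$.

Divide $[0,\infty)$ into intervals of length $\tau=r^{9/5}$. For a small
$c_*\in(0,1]$, to be chosen last, call such an interval $I$ \emph{quiet} if
\begin{equation}\label{quiet}
\Delta_I+\int_I\D'\le c_*\,\frac{\tau L^2}{n\ell}.
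\end{equation}
The other intervals have total length $O(n\ell/(c_*L))$. We let $Z$ consist
of these intervals and the bad times.

It remains to show that $V(t)$ is empty at every good time of a quiet
interval $I$. Suppose instead that $K=V(t_0)\ne\emptyset$ for a good
$t_0\in I$. The constants below do not depend on $c_*$.

\medskip\noindent
\emph{Step 2: the defects hardly move during $I$.}
Let $\eta$ be a cutoff at scale $s\in[r,4\delta]$. At a good time,
\[
\lambda^{-1}\int\eta|u|^2\lesssim\lambda^{-1}s^2\|u\|_6^2\lesssim s^2L^6 .
\]
Also $\tau s^{-7/10}\le r^{1/10}s$. So Lemma \ref{lem_flux} and
\eqref{quiet} give
\begin{equation}\label{cont}
\Big|\int\eta\,(e(t)-e(t'))\Big|=s\,\neglig
\qquad\text{for good }t,t'\in I .
\end{equation}

Let $x\in V(t)$. By Proposition \ref{prop_clear}(a) and \eqref{cont}, we
have $\Theta(x,2r)\gtrsim L$ at time $t'$. If $\dist(x,V(t'))\ge r_1$, then
part (b) of the same proposition would make this quantity negligible. Thus
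\begin{equation}\label{haus}
V(t)\subset K_{r_1},\qquad K\subset V(t)_{r_1}
\qquad\text{for all good }t\in I .
\end{equation}

\medskip\noindent
\emph{Step 3: the maximal density.}
Let $\{x_i\}$ be a maximal $\delta$-separated subset of $K$. Let $\eta_i$ be
a cutoff at scale $4\delta$ about $x_i$, and put
\[
m_i=L^{-1}\int\eta_ie(t_0),\qquad
\Lambda=\sup_{x\in\R^3,\ s\ge\delta}\ \frac1s\sum_{x_i\in B_s(x)}m_i .
\]
Then $m_i\gtrsim\delta$ and $\sum m_i\lesssim1$, so that
$1\lesssim\Lambda<\infty$. By \eqref{cont}, $L^{-1}\int\eta_ie(t)$ lies
between $m_i/2$ and $2m_i$ at every good $t\in I$.

Fix a good $t\in I$, and let $O$ and $\sigma$ be as in Proposition
\ref{prop_out}. We claim that
\[
\sigma(B_s(x))\lesssim\Lambda s\qquad\text{for all }x,s .
\]
By \eqref{haus}, $\sigma$ is carried by the balls $B_{2\delta}(x_i)$. This
proves the claim for $s\ge\delta$. If $s<\delta$ and $\sigma(B_s(x))>0$,
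then $B_\delta(x)\subset B_{4\delta}(x_i)$ for some $i$. In that case
\eqref{almost} gives
$\Theta(x,s)\lesssim Lm_i/\delta\le L\Lambda$, as required.

Since $\sigma(\R^3)\lesssim1$, the claim and \eqref{out2} imply that
\begin{equation}\label{bL2}
\|b\|_{L^2(O)}^2\lesssim1+\iint\frac{d\sigma(y)\,d\sigma(y')}{|y-y'|+r}
\lesssim\Lambda\log\frac1r\lesssim\Lambda n\ell .
\end{equation}
By \eqref{haus}, $O$ contains the complement of $K_{2r_1}$.

\medskip\noindent
\emph{Step 4: the defects exert a large force.}
Choose $x_0$ and $s\ge\delta$ for which the quotient defining $\Lambda$ is
at least $\Lambda/2$. Put
\[
R=9s,\qquad \Omega=\bigcup_iB_{8\delta}(x_i),\qquad
X(x)=\frac{x-x_0}{\max(|x-x_0|,R)} .
\]
These do not depend on time. We have $|\Omega|\lesssim\delta^2$ and
$K_{2r_1}\subset\Omega$. The supports of the $\eta_i$ have bounded overlap,
so $\int_{\Omega\cap B_R(x_0)}e\gtrsim L\Lambda R$ at every good $t\in I$.
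We again fix such a time.

In $B_R(x_0)$ we have $S:\nabla X=(e+2F)/R$. Outside this ball,
\[
S:\nabla X=\frac{2F+|X\cdot\nabla d|^2}{|x-x_0|}\ge0 .
\]
Hence $\int_\Omega S:\nabla X\gtrsim L\Lambda$. For a vector $v$, put
$S[v]=\frac12|v|^2I-v\otimes v$. The same computation shows that
$S[v]:\nabla X\ge0$ everywhere.

By \eqref{a},
\[
\int_\Omega|a|^2|\nabla X|\lesssim\|a\|_6^2|\Omega|^{2/3}/\delta=\neglig .
\]
Outside $\Omega$, \eqref{out1} shows that $S$ equals $S[j]$ up to an error
of norm $O(\ep^\theta L)$ in $L^1$. Moreover
\[
S[j]=S[a]+S[b]+O(|a||b|).
\]
We discard the nonnegative term $S[b]:\nabla X$. Since
$|\nabla X|\lesssim|x-x_0|^{-1}$, the cross term is controlled by \eqref{a}
and \eqref{bL2}. We obtain
\begin{equation}\label{vir}
\int(S-S[a]):\nabla X\ge cL\Lambda-C\|h\|(\Lambda n\ell)^{1/2}-\neglig .
\end{equation}

Now $\Dv S=-\nabla d^Th$ and $\Dv S[a]=-qa$. Both tensors and their
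divergences are integrable, so the left side of \eqref{vir} equals
\[
\int h\cdot(X\cdot\nabla d)-\int q\,X\cdot a .
\]
Let $\varphi$ be the field given by Lemma \ref{lem_field} for $K$ and $X$.
On $K_{2r_1}$, the integral of $h\cdot((X-\varphi)\cdot\nabla d)$ is
negligible by \eqref{phi2}. On the complement of $K_{2r_1}$ we substitute
$\nabla d=id\otimes(a+b)+g$ and use \eqref{out1}. The left side of
\eqref{vir} becomes
\begin{align*}
\int h\cdot(\varphi\cdot\nabla d)
&+\int_{\R^3\setminus K_{2r_1}}q\,(X-\varphi)\cdot b\\
&-\int_{\R^3\setminus K_{2r_1}}q\,\varphi\cdot a
-\int_{K_{2r_1}}q\,X\cdot a+\neglig .
\end{align*}
The last two integrals are
$O(\|h\|\,\|a\|_6|K_{2r_2}|^{1/3})$, which is negligible. The second
integral is controlled by \eqref{bL2}. Therefore, at every good $t\in I$,
\begin{equation}\label{force}
\int h\cdot(\varphi\cdot\nabla d)\ge
cL\Lambda-C(\D'\Lambda n\ell)^{1/2}-1 .
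\end{equation}

\medskip\noindent
\emph{Step 5: the fluid cannot balance this force.}
Choose $\chi\ge0$ in $C_c^\infty(I)$ with $\int\chi=1$,
$\chi\lesssim\tau^{-1}$ and $|\chi'|\lesssim\tau^{-2}$. Testing
\eqref{lc.a} with $\chi(t)\varphi(x)$ gives
\begin{align}
\int\chi\int h\cdot(\varphi\cdot\nabla d)
={}&\frac1\lambda\int\chi'\int u\cdot\varphi
+\frac1\lambda\int\chi\int u\otimes u:\nabla\varphi\nonumber\\
&-\frac\nu\lambda\int\chi\int\nabla u:\nabla\varphi .\label{mom}
\end{align}
By \eqref{phi1},
\[
\Big|\int u\cdot\varphi\Big|=\Big|\int\curl u\cdot\psi\Big|
\lesssim r_2^2\|\nabla u\|,\qquad
\Big|\int u\otimes u:\nabla\varphi\Big|\lesssim r_2^{1/3}\|\nabla u\|^2 .
\]
Since $r_2^2/\tau=r^{1/5}\delta^{-4}\le\delta^{16}$, the first two terms on
the right of \eqref{mom} are negligible.

At a good time, $K_{2r_2}\setminus K_{2r_1}\subset Y(t)$ by \eqref{haus}.
So \eqref{phi1}, \eqref{phi2} and $\lambda^{-1}\le n^2$ give
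\[
\frac1\lambda\Big|\int\nabla u:\nabla\varphi\Big|
\lesssim\frac{\ell^{1/2}}\lambda\|\nabla u\|_{L^2(Y(t))}+\neglig
\lesssim(\D'n\ell)^{1/2}+\neglig .
\]
At almost every bad time, both this integral and
$\int h\cdot(\varphi\cdot\nabla d)$ are $O(L\D^{1/2})$, and hence
$O(L^{-2}\D)$. By \eqref{quiet}, the bad times therefore contribute $O(1)$
to \eqref{mom}. They also carry only $O(L^{-4})$ of the mass of
$\chi\,dt$.

We insert \eqref{force} into \eqref{mom}, and use the Cauchy--Schwarz
inequality in time together with \eqref{quiet}. This gives
\[
L\Lambda\lesssim c_*^{1/2}L\,(1+\Lambda^{1/2})+1 .
\]
Since $\Lambda\gtrsim1$, this is false when $c_*$ and $\ep$ are small.
\end{proof}

The theorem also covers larger energies. The scaling
\[
(u,d)(x,t)\mapsto\big(Ru(Rx,R^2t),\,d(Rx,R^2t)\big)
\]
divides both $\ep$ and $\E$ by $R$. Thus, if $\E(0)\le R\log(R/\ep)$, the
theorem holds with $\ep$ replaced by $\ep/R$ and with the bound on $|Z|$
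multiplied by $R^2$.

\section{Vortex Rings and Sharpness}\label{sec_ring}

A solution is \emph{axisymmetric} if $d$ is invariant, and $u$ is
equivariant, under rotations about the $x_3$-axis. As an example of initial
data, take
\begin{equation}\label{ring}
u_0=0,\qquad d_0=\frac{z}{\max(|z|,\ep)},\qquad
z(x)=\frac{|x|^2-1+2ix_3}{|x|^2+1}.
\end{equation}
These data have energy $O(L)$. Their vorticity $J/\pi$ converges in
distributions to the oriented unit circle in the plane $x_3=0$.

\begin{thm}\label{thm2}
Let $(u,d)$ be an axisymmetric suitable weak solution satisfying
\eqref{hyp}. Let $\xi$ be a smooth vector field with compact support
disjoint from the axis. Then, for $t\in\T$,
\begin{equation}\label{slow}
\Big|\int\xi\cdot(J(t)-J(0))\Big|
\lesssim(t\sqrt\lambda\,L\ell)^{1/2}+L^{-1/2}.
\end{equation}
In particular, there is $c>0$ such that for the data \eqref{ring} and
small $\ep$,
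\[
\inf_{\R^3}|d(t)|<\frac12\qquad\text{for almost every}\quad
t\le\frac c{\sqrt\lambda\,|\log\ep|\,\log|\log\ep|}.
\]
\end{thm}

\begin{proof}
Let $n=\lceil\lambda^{-1/2}\rceil$, and let $s$ run over the values
$2^{-k}\delta$ with $1\le k\le n$. By \eqref{hyp}, all of them exceed
$\ep^\theta$. Put
\[
H(t)=\frac1n\sum_s\int\xi\cdot J^{(s)} .
\]
By \eqref{jsj}, $\pi H=\int\xi\cdot J+O(\delta L)$. Since
$u\cdot\nabla d=\Dv(d\otimes u)$, we have
$|\partial_td_s|\lesssim\langle|h|\rangle_s+s^{-1}\langle|u|\rangle_s$.
Hence \eqref{cartan} gives
\begin{equation}\label{Hp}
|H'|\lesssim\frac1n\sum_s\int_{E_s\cap\supp\xi}
\Big(\frac{\langle|h|\rangle_s}s+\frac{\langle|u|\rangle_s}{s^2}\Big).
\end{equation}

Near $\supp\xi$, the function $|u|$ is an $H^1$ function of two variables.
The mean of such a function over a disc of radius $s$ is at most
$C|\log s|^{1/2}$ times its norm. Therefore, on $\supp\xi$,
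\begin{equation}\label{ubar}
\langle|u|\rangle_s\lesssim(\ell+n)^{1/2}\|\nabla u\|
\lesssim(\ell\D/n)^{1/2}.
\end{equation}

Consider a good time, and apply Proposition \ref{prop_out} with $r=s$. The
measure $\sigma$ is invariant under rotations and has mass $O(1)$. So
$\sigma(B_\rho(x))\lesssim\rho$ for all $\rho>0$ and all $x$ near
$\supp\xi$. Let $x\in\supp\xi$ satisfy $\dist(x,V)\ge C_2s$, where
$C_2\ge8$. From \eqref{a}, \eqref{out1} and \eqref{out2} we get
\[
\langle w+s|\nabla d|\rangle_s(x)
\lesssim C_2^{-1}+s^{1/2}L^3+s^{-1/2}\ep^\theta .
\]
For a large fixed $C_2$, \eqref{osc} shows that $x\notin E_s$. Thus
$E_s\cap\supp\xi\subset V_{C_2s}$, and this set has measure $O(s^2)$.

The function $\sum_ss^{-1}\one_{V_{(C_2+1)s}}$ is comparable to its largest
term, so its $L^2$ norm is $O(n^{1/2})$. By \eqref{Hp} and \eqref{ubar},
\[
|H'|\lesssim n^{-1/2}\|h\|+(\ell\D/n)^{1/2}\lesssim(\ell\D/n)^{1/2}
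\]
at good times. At bad times we use $|E_s|\lesssim s^2L$, and obtain
$|H'|\lesssim L^{3/2}\D^{1/2}\le L^{-3/2}\D$. Integration in time, with
$\int\D\lesssim L$, proves \eqref{slow}.

Finally, suppose that $|d|\ge1/2$ everywhere. Then $j/|d|^2$ is curl-free
and differs from $j$ by $O(\ep L)$ in $L^1$. Hence
$\int\xi\cdot J=O(\ep L)$. The last assertion follows by choosing $\xi$ with
nonzero circulation around the unit circle.
\end{proof}

\section{The Limit System}\label{sec_limit}

We now take $\lambda=\lambda_1/L$, with $\lambda_1>0$ fixed. The condition
$\E(0)\le C_0L$ then says that the physical energy
$\int(\frac12|u|^2+\lambda e)$ is bounded. The fluid, the phase and the
defects may each carry a part of it of order one.

\begin{thm}\label{thm3}
Let $(u_\ep,d_\ep)$ be suitable weak solutions with $\lambda=\lambda_1/L$
and $\E(0)\le C_0L$. Along a subsequence as $\ep\to0$,
\[
u_\ep\to U,\quad L^{-1/2}j(d_\ep)\to\mathsf a\quad\text{in }L^2_{\rm loc},
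\qquad L^{-1}e(d_\ep)\to\tfrac12|\mathsf a|^2\quad\text{in }L^1_{\rm loc},
\]
on $\R^3\times[0,\infty)$. The limits belong to
$L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ and form a weak solution of
\begin{subequations}\label{limit}
\begin{gather}
U_t+U\cdot\nabla U+\nabla p=\nu\Delta U
-\lambda_1\Dv(\mathsf a\otimes\mathsf a),\qquad \dv U=0,\\
\mathsf a_t+\nabla(U\cdot\mathsf a)=\gamma\Delta\mathsf a,\qquad
\curl\mathsf a=0 .
\end{gather}
\end{subequations}
Its initial data are the weak limits of $u_\ep(0)$ and
$L^{-1/2}j(d_\ep(0))$.
\end{thm}

If we write $\mathsf a=\nabla\vartheta$, then \eqref{limit} is the
simplified Ericksen--Leslie system for the unit director $e^{i\vartheta}$.

\begin{proof}
We omit the index $\ep$, and put $\hat a=L^{-1/2}a$. By the energy law and
\eqref{a}, both $u$ and $\hat a$ are bounded in
$L^\infty_tL^2_x\cap L^2_t\dot H^1_x$. By \eqref{lc.a} and the Aubin--Lions
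lemma, $u$ is precompact in $L^2_{\rm loc}$.

Theorem \ref{thm1} gives $|Z|\lesssim\ell L^{-1/2}\to0$. We use
\eqref{free} outside $Z$ and the energy bound on $Z$. It follows that
$L^{-1/2}j-\hat a\to0$ in $L^2(\R^3\times(0,T))$ for every $T$. It also
follows that
\[
L^{-1}\nabla d^T\nabla d-\hat a\otimes\hat a\to0,\qquad
L^{-1}e-\tfrac12|\hat a|^2\to0
\]
in $L^1(\R^3\times(0,T))$. At each time in $\T$, \eqref{jac} shows that the
curl of $L^{-1/2}b$ tends to zero in distributions. Hence $L^{-1/2}b$ tends
weakly to zero at each such time.

It remains to find the equation for $j$. Fix $\xi\in C_c^\infty(\R^3;\R^3)$,
and let $\ep<s<\sqrt\ep$. By \eqref{cartan},
\begin{equation}\label{jeq}
\frac d{dt}\int\xi\cdot j^{(s)}
=-\int(\dv\xi)\,N(d_s)\wedge\partial_td_s+2\pi\int\xi\cdot f^{(s)} .
\end{equation}
By \eqref{jsj}, the integral on the left is
$\int\xi\cdot j+O(\sqrt\ep\,L)$. The norm of $d_t$ in $L^{3/2}$ of a fixed
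ball is $O(L^{1/2}\D^{1/2})$. The $L^3$ norms of $N(d_s)-d$ and of
$\Phi_s*(d\dv\xi)-d\dv\xi$ are $O((\ep L)^{1/3})$. We may therefore replace
$N(d_s)\wedge\partial_td_s$ in \eqref{jeq} by
\[
d\wedge d_t=\gamma q-u\cdot j,
\]
with an error that tends to zero in $L^1(0,T)$.

We average the last term of \eqref{jeq} over $s$, with the measure
$2\,ds/(Ls)$. For $t\notin Z$ it vanishes, because $E_s$ is empty by
\eqref{osc} and Proposition \ref{prop_clear}(b). For $t\in Z$ we use
\begin{align*}
(u\cdot\nabla d)_s(x)-u_s\cdot\nabla d_s(x)
&=\int\nabla\Phi_s(x-y)\cdot(u(y)-u_s(x))\,d(y)\,dy\\
&=O(\langle|\nabla u|\rangle_s(x)).
\end{align*}
This gives
\[
f^{(s)}=u_s\times J^{(s)}+O\big(s^{-1}\one_{E_s}M(|h|+|\nabla u|)\big).
\]
Since $2\pi J^{(s)}=\curl j^{(s)}$ and $\|j^{(s)}\|\lesssim L^{1/2}$, an
integration by parts bounds the contribution of the first term by
$O(L^{1/2}\|\nabla u\|)$. By \eqref{count} with $k=1$, the average of the
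second term contributes $O(L^{-1/2}(\|h\|+\|\nabla u\|))$. Both are
$O(\D^{1/2})$,because $\lambda=\lambda_1/L$. Their integral over $Z$ is
therefore $O(|Z|^{1/2}L^{1/2})=o(L^{1/2})$.

Dividing by $L^{1/2}$, we conclude that for $t\in\T\cap[0,T]$,
\[
\int\xi\cdot(\hat a(t)-\hat a(0))
=-\int_0^t\!\!\int(\dv\xi)\,(\gamma\dv\hat a-u\cdot\hat a)+o(1).
\]
The integrals on the right are equicontinuous in $t$. So, along a
subsequence, $\hat a(t)$ converges weakly in $L^2$ for almost every $t$.
Together with the bound in $L^2_t\dot H^1_x$, this gives strong convergence
in $L^2_{\rm loc}$. We may now pass to the limit in the last identity and in
the weak form of \eqref{lc.a}.
\end{proof}

\section{Concluding remarks}

\noindent
{\bf The fast time scale.}
Theorems \ref{thm1} and \ref{thm2} determine how long line defects live,
up to logarithms of $L$. They do not describe how the defects move during
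that time. For fixed coefficients, a formal argument suggests motion by
curvature on the time scale $1/L$, with a mobility given by a planar
travelling wave of the kind studied in \cite{RK,KLM}. We have not proved
this, and we have not removed the factors $\log L$.

\medskip\noindent
{\bf The exceptional times.}
The set $Z$ need not be an initial interval. For arbitrary data, our
estimates do not prevent the fluid from creating new loops at a later time.
Theorem \ref{thm1} bounds the total time during which any loop is present.

\medskip\noindent
{\bf Compact manifolds.}
The geometry of $\R^3$ enters through the dilation used in Step 4 of the
proof of Theorem \ref{thm1}. On a compact manifold, which is the setting of
\cite{Sh}, a defect may rest on a closed geodesic. There one should expect
defects to relax instantly to geodesic networks. We leave this question
open.

\end{document}
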